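\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MA}{MA}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}

\begin{document}
\title{Normal Limits of K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a flat degeneration of compact K\"ahler manifolds over the disc which is K\"ahler at one point of the punctured disc. We prove that a normal central fiber lies in Fujiki's class $\cC$ if and only if its resolution satisfies $b_1=2h^{0,1}$. This condition holds automatically when the central fiber has rational singularities and the K\"ahler class is monodromy invariant, and in particular when the central fiber is smooth. The upper volume is not assumed to be finite. The main step is to show that every normal limit of K\"ahler manifolds with fixed volume and locally bounded mass lies in class $\cC$.
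\end{abstract}
\maketitle

\section{Introduction}

By a \emph{normal degeneration} we mean a proper flat holomorphic map
\[
\pi:\cX\to\Delta
\]
with connected fibers $X_t$ of dimension $n\ge2$, such that $X_t$ is a K\"ahler manifold for $t\in\Delta^*$ and $X_0$ is normal. It is \emph{K\"ahler at} $t_0\in\Delta^*$ if, over a neighborhood of $t_0$, some closed real $(1,1)$-form is positive on the fibers. Even a smooth $X_0$ can fail to be K\"ahler \cite{Hi62}. One therefore asks whether $X_0$ lies in \emph{Fujiki's class $\cC$}, that is, whether it is bimeromorphic to a compact K\"ahler manifold.

Suppose first that $X_0$ is smooth. If $\pi$ is K\"ahler at one point, Li \cite[Theorem 1.2]{Li} constructs on $X_0$ a closed positive current $T$ with $\int T_{ac}^n>0$. Through \cite{BGL} this gives $X_0\in\cC$ provided the upper volume of $X_0$ is finite. Xia and Zhang \cite{XZ} have since shown that the upper volume of a compact complex manifold can be infinite. Unconditional results were obtained for projective fibers in \cite[Theorem 1.5]{Li}, after Popovici \cite{Po13}, and for fibers with $c_1=0$ by Li \cite{Li2} and Liu--Shen \cite{LS}.

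For singular $X_0$, the corresponding questions about Moishezon spaces are discussed by Koll\'ar \cite{Kol}. Here some condition is necessary. Contracting one cycle of a suitable hyperbolic Inoue surface gives a normal surface, with a single log canonical point, which deforms to smooth rational surfaces \cite[Chapter III]{Loo}. Its resolution has $b_1=1$, so it is not in class $\cC$. Our main result shows that an obstruction in degree one is the only one, in every dimension.

\begin{theo}\label{main}
Let $\pi:\cX\to\Delta$ be a normal degeneration which is K\"ahler at some point of $\Delta^*$, and let $\widetilde X_0$ be a resolution of $X_0$. Then
\[
X_0\in\cC\quad\Longleftrightarrow\quad b_1(\widetilde X_0)=2h^{0,1}(\widetilde X_0).
\]
\end{theo}

For rational singularities the obstruction disappears.

\begin{theo}\label{rational}
Let $\pi:\cX\to\Delta$ be a normal degeneration. Assume that some class in $H^2(\pi^{-1}(\Delta^*),\RR)$ is K\"ahler on the fibers over a nonempty open set. If $X_0$ has rational singularities, then $X_0\in\cC$.
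\end{theo}

For smooth $X_0$ the hypothesis of Theorem~\ref{rational} is exactly that of \cite[Theorem 1.2]{Li}. So in that case we obtain a K\"ahler current, with no assumption on the upper volume. The projective statement of \cite{Li} has the following counterpart.

\begin{theo}\label{projective}
Let $\pi:\cX\to\Delta$ be a normal degeneration with $X_t$ projective for all $t\ne0$. Then $X_0$ is Moishezon if and only if $b_1(\widetilde X_0)=2h^{0,1}(\widetilde X_0)$.
\end{theo}

All three results come from a theorem in which no family is needed. We say that compact complex manifolds $X_j$ \emph{converge on} a complex manifold $Y$ if there are open sets $K_j$ exhausting $Y$ and smooth open embeddings $K_j\to X_j$ under which the complex structures converge in $C^\infty_{loc}(Y)$.

\begin{theo}\label{sequence}
Let $X$ be a connected normal compact complex space of dimension $n\ge2$. Let $(X_j,\omega_j)$ be connected compact K\"ahler manifolds converging on $X^{\reg}$. If $\int_{X_j}\omega_j^n=1$ and the $\omega_j$ have bounded mass on each compact subset of $X^{\reg}$, then $X\in\cC$.
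\end{theo}

We do not know how to remove the hypothesis on $\pi$ from Theorem~\ref{main}. Nor do we prove the Boucksom--Demailly--P\u aun conjecture \cite[Conjecture 1.3]{Li}: our argument uses the approximating K\"ahler manifolds, and not only the limit current.

Here is the plan. Following Demailly--P\u aun \cite{DP04}, we work with a potential $\Phi(x,y)$ having a logarithmic pole on the diagonal. In Section~\ref{sec:pole} we choose it so that the pole costs little volume. The Monge--Amp\`ere energy of the $X_j$ then shows that the pole of $\Phi(x,\cdot)$ is isolated at a scale polynomial in the distance from $x$ to an analytic set $D$. If $D$ is a union of K\"ahler hypersurfaces, there are Hermitian metrics whose torsion decays fast enough along them to integrate by parts at that scale. This yields a K\"ahler current in Section~\ref{sec:current}. The hypersurfaces are made K\"ahler by induction on dimension, using deformation to the normal bundle.

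\section{Preliminaries on potentials and volumes}

We normalize $dd^c$ by $(dd^c\log|z|)^n=\delta_0$. Lelong numbers are denoted by $\nu(u,x)$, and $E_a(u)=\{\nu(u,\cdot)\ge a\}$ is analytic by Siu's theorem. A compact manifold is in class $\cC$ if and only if it carries a K\"ahler current \cite[Theorem 3.4]{DP04}. For standard pluripotential theory we refer to \cite{GZ}.

\subsection{Quasi-plurisubharmonic functions}
Let $(P,g)$ be a connected compact Hermitian manifold, scaled to have diameter at most $1/2$, and put $d(x,\emptyset)=1/2$. For a $\theta$-psh function $u$ let $u^r(y)=\sup_{B(y,r)}u$. Fix a smooth radial probability measure with compact support in the unit ball of $\CC^n$. In a chart, let $\varrho_{y,r}$ be its image under $z\mapsto y+rz$. Convexity in $\log r$ and Harnack's inequality give, for small $r$ and with $C$ independent of $u$,
\begin{equation}\label{scale}
u^{2r}\le u^r+C,\qquad u^r\ge\sup u+C\log r,\qquad
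\Bigl|\int u\,d\varrho_{y,r}-u^r(y)\Bigr|\le C.
\end{equation}

\begin{lemm}\label{loj}
Let $F\not\equiv-\infty$ be psh near a closed ball $\overline B\subset\CC^k$, and let $a>0$. There is $N$ such that, for $p\in\frac12B$ and small $r$,
\[
\sup_{B(p,r)}F\ge\tfrac32a\log r+N\log\min\{d(p,E_a(F)),\tfrac12\}.
\]
\end{lemm}
\begin{proof}
Take $l\ge2k/a$ and finitely many functions $h$ with $\int_B|h|^2e^{-2lF}<\infty$ which generate the multiplier ideal of $lF$ on $\frac34B$. This ideal has order at most $l\nu(F,p)$ at $p$ \cite[Proposition 3.1]{Dem92}. So the derivatives $D^\gamma h$ with $|\gamma|<la$ have no common zero outside $E_a(F)$. Cauchy's estimate gives
\[
|D^\gamma h(p)|\le Cr^{-|\gamma|-k}\exp\bigl(l\sup\nolimits_{B(p,r)}F\bigr),
\]
and the \L ojasiewicz inequality finishes the proof.
\end{proof}

\subsection{Volume and energy}
On a compact K\"ahler manifold of dimension $k$, let $\vol(\gamma)$ be the supremum of $\int T_{ac}^k$ over the positive currents $T$ in the class $\gamma$. It equals $\gamma^k$ for K\"ahler $\gamma$, and is zero if there is no such current. We use two results.
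\begin{enumerate}
\item[(V1)] If $\gamma$ is pseudo-effective and $\mu$ is a smooth probability measure, some positive current $T\in\gamma$ satisfies $T_{ac}^k\ge\vol(\gamma)\mu$ \cite{Bou}.
\item[(V2)] If $\gamma$ is K\"ahler and $E$ is a smooth connected hypersurface, then
\[
\vol(\gamma)-\vol(\gamma-sE)\le k\int_0^s\vol\bigl((\gamma-\sigma E)|_E\bigr)\,d\sigma .
\]
Indeed, on the big cone the derivative of $\vol$ in the direction $E$ is $k$ times the restricted volume \cite{WN,Vu}.
\end{enumerate}

Let $\theta$ represent a K\"ahler class of volume one, and write $\MA(u)=(\theta+dd^cu)^k$. The energy $\cE$ is the primitive of $\MA$ on bounded $\theta$-psh functions. It satisfies
\begin{equation}\label{concave}
\int(u-v)\MA(u)\le\cE(u)-\cE(v)\le\int(u-v)\MA(v).
\end{equation}
If $w$ is the largest $\theta$-psh function below $\min(u,v)$, then by \cite{Dar}
\begin{equation}\label{roof}
\MA(w)\le\mathbf 1_{\{w=u\}}\MA(u)+\mathbf 1_{\{w=v\}}\MA(v).
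\end{equation}
Finally, let $u_\zeta$ be a smooth family of K\"ahler potentials over a disc, and write $\theta=dd^cq$ locally. Let $c$ be the minimum of the Levi form of $q+u$ over all lifts of $\partial/\partial\zeta$. Then (see \cite{Sem,GZ})
\begin{equation}\label{semmes}
\partial_\zeta\partial_{\bar\zeta}\,\cE(u_\zeta)=\int c\,\MA(u_\zeta).
\end{equation}

\subsection{Two lemmas on class $\cC$}

\begin{lemm}\label{components}
Let $Z$ be a compact manifold whose proper subvarieties are all in class $\cC$, and let $\mathfrak b\ne0$ be a coherent ideal. There is a projective modification $Z'\to Z$ from a manifold, isomorphic outside $V(\mathfrak b)$, on which $\mathfrak b$ defines a simple normal crossing divisor with K\"ahler components.
\end{lemm}
\begin{proof}
We use induction on $\dim V(\mathfrak b)$. By Hironaka's Chow lemma \cite{Hi75}, each component $W$ of $V(\mathfrak b)$ has a blow-up $W'\to W$ with nowhere dense center such that $W'$ is projective over a compact K\"ahler manifold. Let $\mathfrak a\subset\cO_Z$ be the product of the ideals of these centers. Apply the induction hypothesis to $\mathfrak a$, and then principalize $\mathfrak b$ by further blow-ups. Each component of the resulting divisor maps projectively to some $W'$ or to a K\"ahler component of the divisor of $\mathfrak a$. Hence it is K\"ahler.
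\end{proof}

\begin{lemm}\label{push}
Let $p:\PP(V)\to Z$ be a projective bundle over a compact manifold. Suppose that a closed positive $(1,1)$-current $R$ on $\PP(V)$ dominates a Hermitian form on an open set meeting every fiber. Then $Z$ carries a K\"ahler current.
\end{lemm}
\begin{proof}
We may assume that the fibers have dimension $r\ge1$. Multiply $R$ by a large constant so that its degree $k$ on the fibers is an integer. Over a ball in $Z$, it is the curvature of a metric $e^{-2U}$ on $\cO(k)$, with $U$ unique up to a pluriharmonic function on the base. The $L^2$ metric on
\[
p_*\bigl(K_{\PP(V)/Z}\otimes\cO(k)\otimes\mathcal I(U)\bigr)
\]
has semipositive curvature, and so does its determinant (\cite{BP}, \cite[Theorem 21.1 and Proposition 25.1]{HPS}). If $\varphi$ is the local weight of the determinant, the currents $dd^c\varphi$ glue on $Z$.

Choose a product of balls $B\times B'$ in a trivialization on which $R$ dominates a large multiple of the Hermitian form. For almost every $z\in B$, the Bergman density of the fiber is at least $c>0$ almost everywhere on $\frac12B'$. To see this, extend a value at $w_0$ to $B'$ by Ohsawa--Takegoshi, multiply by a cutoff $\chi$, and correct by the $L^2$ estimate for the weight $U+r\chi\log|w-w_0|$.

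For $z_0\in B$, the weight $U-\chi(w)|z-z_0|^2$ is still psh. It gives a psh determinant weight $\varphi'$. The bound on the Bergman density and $\det(1+A)\ge1+\operatorname{tr}A$, for $A\ge0$, give near $z_0$
\[
c'|z-z_0|^2\le\varphi-\varphi'\le C|z-z_0|^2 .
\]
Thus $\varphi-c'|z|^2$ satisfies the submean inequality on small discs centered at $z_0$. As $z_0$ is arbitrary, it is psh.
\end{proof}

\section{K\"ahler approximations}

We write $\alpha\boxplus\alpha$ for the sum of the two pullbacks of $\alpha$ to a square.

\begin{defi}\label{def}
A connected compact manifold $P$ of dimension $n\ge2$ is \emph{approximable} if there are a dense Zariski open set $P^\circ$, connected compact manifolds $X_j$ converging on $P^\circ$, K\"ahler classes $\alpha_j$ with $\alpha_j^n=1$, and smooth forms $\theta_j\in\alpha_j$, with the following properties.
\begin{enumerate}
\item[(A1)] The $\theta_j$ converge in $C^\infty_{loc}(P^\circ)$ to a smooth closed form $\theta$ on $P$. After adding constants, every sequence of $\theta_j$-psh functions has a subsequence converging in $L^1_{loc}(P^\circ)$ to a $\theta$-psh function on $P$.
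\item[(A2)] Let $E_j$ be the exceptional divisor of the blow-up of the diagonal of $X_j^2$. There is $C_0>0$ such that, for all $j$ and $0<s\le1$,
\[
\vol(\alpha_j\boxplus\alpha_j-sE_j)\ge\tbinom{2n}{n}(1-C_0s^n).
\]
\end{enumerate}
\end{defi}

On a coordinate ball in $P^\circ$ there are holomorphic coordinates of $X_j$ converging smoothly to the given ones \cite{Ham}. So the usual compactness theorems for psh functions apply. A smooth modification of an approximable manifold is approximable: shrink $P^\circ$ and pull back $\theta$.

\subsection{Normal spaces}
Let $X$ be a connected normal compact space with singular locus $\Sigma$. Fix a resolution $\widetilde X\to X$, isomorphic over $X^{\reg}$, with an effective divisor $F$ supported exactly over $\Sigma$ such that $-F$ is relatively ample. Psh functions extend across $\Sigma$ \cite{GR}; in particular those on $X^{\reg}$ are constant.

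\begin{lemm}\label{normal}
\begin{enumerate}
\item Every closed positive $(1,1)$-current $T$ on $X^{\reg}$ extends to a closed positive current on $\widetilde X$.
\item Let $\theta$ be a smooth closed real $(1,1)$-form on $\widetilde X$. After adding to $\theta$ a multiple of a suitable curvature form of $F$, every $\theta$-psh function on $X^{\reg}$ extends to $\widetilde X$.
\item Let $X_j$ converge on $X^{\reg}$, and let $f_j$ be quasi-psh functions on $X_j$ whose Hessians are bounded below uniformly on each compact subset of $X^{\reg}$. After adding constants, a subsequence converges in $L^1_{loc}(X^{\reg})$.
\end{enumerate}
\end{lemm}
\begin{proof}
(1) Take a local finite map $p$ from $X$ onto a ball. The current $p_*T$ extends across $p(\Sigma)$, which has codimension at least two \cite{Har}. Write it as $dd^cu$. Over the complement of the branch divisor, $T\le dd^c(u\circ p)$. The rest of $T$ is a finite combination of divisors, by the support theorem. So $T$ has finite mass on $\widetilde X$, and the Skoda--El Mir theorem applies.

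(2) By relative ampleness, there are a metric on $F$ and constants $C,C'$ such that $u+C\log|s_F|+C'|z|^2$ is psh for every $\theta$-psh function $u$ on $X^{\reg}$. Here $z$ is a local embedding of $X$. Hence $u+C\log|s_F|$ is bounded above.

(3) Since $\dim\Sigma\le n-2$, the set $\Sigma$ has arbitrarily small neighborhoods with a smooth exhaustion $\psi$ whose Levi form has at least two positive eigenvalues on $X^{\reg}$ \cite[Theorem 1]{Dem90}. Fix $c>\max_\Sigma\psi$. Let $K$ be the component of $X\setminus\{\psi\le c\}$ containing a given connected compact subset of $X^{\reg}$. Choose a smooth function $h$ on $K$ equal to $-\log(\psi-c)$ near $\partial K$.

In a positive direction for $\psi$ annihilated by $\partial\psi$, the Levi form of $h$ tends to $-\infty$ at $\partial K$, uniformly for large $j$. So $f_j-h$ attains its maximum in a fixed compact set $K_0\subset K$. Normalizing $\sup_{K_0}f_j=0$ gives $f_j\le h+C$, hence compactness on $K$. A diagonal argument concludes.
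\end{proof}

\begin{prop}\label{start}
Under the hypotheses of Theorem~\ref{sequence}, $\widetilde X$ is approximable. On $X^{\reg}$, the form $\theta$ is cohomologous to a weak limit of the $\omega_j$.
\end{prop}
\begin{proof}
Pass to a subsequence with $\omega_j\to T$. By Lemma~\ref{normal}(1), we can write $T=\theta+dd^c\phi$ on $X^{\reg}$, with $\theta$ as in Lemma~\ref{normal}(2). Take a locally finite cover of $X^{\reg}$ by balls $B_a$, a partition of unity $\chi_a$, and potentials $q_a$ of $\theta$. Choose potentials $\phi_{a,j}$ of $\omega_j$ converging to $q_a+\phi$ in $L^1_{loc}(B_a)$, and set
\[
\theta_j=\omega_j-dd^c\sum\nolimits_a\chi_a(\phi_{a,j}-q_a),
\]
the sum running over a slowly increasing finite set. The pluriharmonic differences $\phi_{a,j}-\phi_{b,j}$ converge smoothly, so $\theta_j\to\theta$. Now (A1) follows from Lemma~\ref{normal}(2) and (3).

By (V2), for (A2) it suffices to show that the class $2\alpha_j+\sigma c_1(\cO(1))$ on $E_j=\PP(TX_j)$ has volume at most $C\sigma^{n-1}$ for $0<\sigma\le1$. Represent it using $\theta_j$ and Hermitian metrics which converge on $X^{\reg}$. Let $S$ be a positive current in this class, with potential $\varphi$.

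The fiberwise maximum of $\varphi$ satisfies the hypothesis of Lemma~\ref{normal}(3). Over a fixed ball $B\Subset X^{\reg}$ it differs from $\varphi$ by a bounded amount in $L^1$ of each fiber. So $S$ has bounded mass on $B\times\PP^{n-1}$, while the trace of its vertical block has mass at most $C\sigma$. Choose $S$ by (V1), for a measure with density bounded below on $B\times\PP^{n-1}$. The arithmetic--geometric mean inequality, with weight $1/\sigma$ in the $n-1$ vertical directions, gives the bound.
\end{proof}

\subsection{Normal bundles}

\begin{prop}\label{cone}
If $P$ is approximable and $Z\subsetneq P$ is a connected closed submanifold with normal bundle $N_Z$, then $P'=\PP(N_Z\oplus\cO)$ is approximable.
\end{prop}
\begin{proof}
Let $e$ be a smooth tubular neighborhood map inducing the identity on $N_Z$, and put $e_\eps(w)=e(\eps w)$. As $\eps\to0$, the pulled back complex structures converge to that of $N_Z$, and $e_\eps^*\theta$ converges to the pullback of $\theta|_Z$.

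For a $\theta$-psh function $u$, put $u_\eps=u\circ e_\eps-\sup_Zu^\eps$. By \eqref{scale}, on each compact set and for small $\eps$,
\[
u_\eps\le C+\ell,\qquad \ell:=C\log(1+|w|^2),
\]
with $C$ independent of the compact set and of $u$. Moreover $\sup u_\eps\ge0$ on a fixed compact set. So these functions are relatively compact in $L^1_{loc}(N_Z)$ as $\eps\to0$. After subtracting $\ell$, their limits extend to $\theta'$-psh functions on $P'$, where $\theta'=\theta|_Z+dd^c\ell$ is smooth on $P'$.

Let $P'^\circ\subset N_Z$ be the complement of the cone defined by the initial forms along $Z$ of the ideal of $P\setminus P^\circ$. Exhaust it by compact sets $K'_k$, and choose $\eps_k\to0$ with $e_{\eps_k}(K'_k)\subset P^\circ$. Then choose $j(k)$ so large that, after pullback to $K'_k$, two conditions hold:
\begin{itemize}
\item the complex structure of $X_{j(k)}$ and the form $\theta_{j(k)}$ are $1/k$-close in $C^k$ to those of $P$;
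\item every $\theta_{j(k)}$-psh function is $1/k$-close in $L^1$ to a $\theta$-psh function.
\end{itemize}
The second is possible by (A1). Adding to $\theta_{j(k)}$ the $dd^c$ of a cutoff of $\ell$ gives (A1) for $P'$. Condition (A2) is unchanged.
\end{proof}

\section{A pole along the diagonal}\label{sec:pole}

Let $P$ be approximable. Fix a smooth probability measure $\mu_0$ with compact support in $P^\circ$. Let $\mu_j$ be a convex combination of $\mu_0$ and a positive volume form of mass one on $X_j$. We take the weight of the latter so small that its contribution to $\int|u|\,d\mu_j$ tends to zero, uniformly over $\theta_j$-psh functions with $\int u\,d\mu_0=0$. A potential is \emph{normalized} if its integral against $\mu_j$, or against $\mu_0$ on $P$, vanishes.

By Yau's theorem there is a normalized $\phi_j$ with $\MA(\phi_j)=\mu_j$. We may assume $\phi_j\to\phi$. We fix the energy $\cE_j$ by $\cE_j(\phi_j)=0$, so that $\cE_j\le0$ on normalized potentials. For small $s>0$, put
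\[
\delta=4nC_0s^n,\qquad\tau=4\delta,\qquad a=\tau s/8 .
\]

\begin{lemm}\label{few}
For all small $s$ there are a ball $B_0\subset P^\circ$ and an integer $m_0$ with the following property. If $v\le\phi$ is $\theta$-psh and $\mu_0\{v<\phi\}\le5\tau$, then $E_{s/36}(v)\cap B_0$ has fewer than $m_0$ points.
\end{lemm}
\begin{proof}
Choose coordinates centered at a point where $\mu_0$ has positive density and $\theta+dd^c\phi$ has a Lebesgue derivative. Dilate them by $s^{-1/2}$. On any fixed ball $\{|z|<R+3\}$, the current $s^{-1}(\theta+dd^c\phi)$ then has a potential $\phi_s$ which converges in $L^1$, as $s\to0$, to a Hermitian quadratic form $Q\ge0$. The function $v_s=\phi_s+(v-\phi)/s$ is psh, and $v_s\le\phi_s$.

Let $z\in E_{s/80}(v)$ with $|z|\le R$, and subtract from $\phi_s$ and $v_s$ the affine part of $Q$ at $z$. For small $s$ we get $v_s\le C+\frac1{80}\log|\cdot-z|$ on $B(z,1)$, with $C$ depending only on $Q$. So $v_s\le-1$ on a ball $B(z,r_0)$, while $\phi_s>-1$ on at least half of that ball. This contributes at least $cs^n$ to $\mu_0\{v<\phi\}$, with $c$ independent of $R$.

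A positive-dimensional component of $E_{s/80}(v)$ meeting $\{|z|<2\}$ would give at least $R/4$ disjoint such balls. Since $5\tau=80nC_0s^n$, this is impossible if $R$ is large and $s$ is then small. Fix such an $s$, and let $B_0=\{|z|<1\}$.

Suppose that functions $v_k$ as in the statement have $k$ points of $E_{s/36}(v_k)$ in $B_0$. We may assume $v_k\to v$. The limit satisfies the same hypotheses, so some closed shell in $\{1<|z|<2\}$ misses $E_{s/80}(v)$. Add a local potential of $\theta$ to all these functions. For small $r_1$, the slope of $v^r$ with respect to $\log r$ on $[r_1,2r_1]$ is less than $s/40$ on the shell. The same holds for $v_k$ with $k$ large.

Consequently the functions $\inf_{r\le r_1}(v_k^r-\frac s{40}\log r)$ are uniformly bounded on the shell. By \cite{Kis} they are psh, with Lelong number at least $\frac s{36}-\frac s{40}$ at $k$ points. Their Monge--Amp\`ere masses on $B_0$ therefore tend to infinity. This contradicts Stokes' theorem and the Chern--Levine--Nirenberg inequality on the shell.
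\end{proof}

Fix such an $s$ with $5\tau<1$.

\begin{prop}\label{pole}
There are an integer $m$, an analytic set $D\subsetneq P$, a closed convex set $\cV$ of normalized $\theta$-psh functions, and a $\theta\boxplus\theta$-psh function $\Phi$ on $P^2$, with the following properties.
\begin{enumerate}
\item Put $w(x)=\int\Phi(x,\cdot)\,d\mu_0$ and $v_x=\Phi(x,\cdot)-w(x)$. For almost every $x$, we have $v_x\in\cV$ and $\nu(v_x,x)\ge s$.
\item Let $\widehat P\to P$ be a smooth modification, and let $\widehat D$ be the union of the exceptional locus and the preimage of $D$. There is $N\ge2$ such that the following holds on $\widehat P$. If $v\in\cV$, $0<\eta\le d(x,\widehat D)^N$ and $0<r\le\eta^N$, then for some $i\in\{1,\dots,m\}$,
\[
v^r\ge\tfrac s2\log r\quad\text{on }\partial B(x,i\eta).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For a smooth probability measure $\varrho$ with compact support in $P^\circ$, let
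\[
I_j(\varrho)=\sup_u\Bigl(\cE_j(u)-(1-\tau)\int u\,d\mu_j-\tau\int u\,d\varrho\Bigr).
\]
By \eqref{concave}, the supremum is attained at the smooth solution of $\MA(u)=(1-\tau)\mu_j+\tau\varrho$. By (A1), the $I_j$ are bounded and equicontinuous in the density of $\varrho$ when its support stays in a compact set. Passing to a subsequence, $I_j\to I$, where
\begin{equation}\label{lip}
I\ge-C,\qquad|I(\varrho)-I(\varrho')|\le\sup_{u\ \theta\text{-psh}}\Bigl|\int u\,d(\varrho-\varrho')\Bigr| .
\end{equation}
For the first inequality take $u=\phi_j$.

\smallskip
\noindent\textbf{Step 1: the potential $\Phi$.}
For a $\theta_j$-psh function $v$, put
\[
b_v=(\theta_j+dd^cv)^n_{ac}/\mu_j,\qquad G(v)=\int b_v^{1/2n}\,d\mu_j\le1 .
\]
The integrand is a concave function of the Hessian with sublinear growth, so $G$ is concave and upper semicontinuous.

Let $\mu$ be a positive smooth probability measure on $X_j$. By (A2) and (V1), some current $T=\theta_j\boxplus\theta_j+dd^c\Psi\ge0$ has Lelong number at least $s$ along the diagonal and satisfies $T_{ac}^{2n}\ge\binom{2n}n(1-C_0s^n)\,\mu\otimes\mu_j$. The determinant of $T_{ac}$ is at most the product of the determinants of its two diagonal blocks. The first block has Monge--Amp\`ere mass at most one on almost every slice. Jensen's inequality therefore gives
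\[
\int G(\Psi(x,\cdot))\,d\mu(x)\ge1-C_0s^n .
\]
The left side is affine in $\mu$, and concave and upper semicontinuous in $\Psi$. Modulo constants, the potentials with the stated Lelong number form a compact convex set. By Ky Fan's minimax theorem one of them, $\Phi_j$, satisfies $G(\Phi_j(x,\cdot))\ge1-C_0s^n$ for almost every $x$. A similar use of duality appears in \cite{Tos}.

Let $v$ be normalized with $G(v)\ge1-C_0s^n$. There is $\lambda_0$, independent of $v$ and $j$, such that $\mu_j\{v\le\phi_j-\lambda_0\}\le(C_0s^n)^2$. By H\"older's inequality, the integral of $b_v$ over $\{v>\phi_j-\lambda_0\}$ is at least $(1-2C_0s^n)^{2n}\ge1-\delta$. For $\lambda\ge\lambda_0$, the function $u=\max(v,\phi_j-\lambda)$ satisfies $\MA(u)\ge b_v\mu_j$ on that set. So \eqref{concave} gives $\cE_j(u)\ge-\lambda_0-\delta\lambda$.

Apply (A1) in each variable. After adding constants and passing to a subsequence, $\Phi_j$ converges to a $\theta\boxplus\theta$-psh function $\Phi$, and so do almost all slices. This function is bounded above, hence extends to $P^2$, and it has Lelong number at least $s$ along the diagonal. Let $\cV$ be the closed convex hull of these normalized slices. Then (1) holds. By concavity of $G$, the last paragraph gives
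\begin{equation}\label{lower}
I(\varrho)\ge-\tau\int\max(v,\phi-\lambda)\,d\varrho-\delta\lambda-C
\qquad(v\in\cV,\ \lambda\ge\lambda_0),
\end{equation}
with $C$ independent of $v$, $\lambda$ and $\varrho$.

\smallskip
\noindent\textbf{Step 2: configurations in $B_0$.}
For $y=(y_1,\dots,y_m)$, put $\varrho_{y,r}=\frac1m\sum\varrho_{y_i,r}$ and $L=\log(1/r)$. Let $W$ be the set of tuples of distinct points of $P^\circ$ with
\[
\liminf_{r\to0}I(\varrho_{y,r})/L\ge a .
\]
By \eqref{scale} and \eqref{lip}, it does not depend on the charts. Choose $C_1$ such that $\int u\,d\varrho_{y_i,r}>-C_1L+1$ for normalized $\theta$-psh $u$, $y_i\in B_0$ and small $r$. Take $m\ge18C_1m_0/s$. We claim that $W\cap B_0^m=\emptyset$.

Suppose $y\in W\cap B_0^m$. Take $r$ small and then $j$ large. Let $u$ be the normalized maximizer for $I_j(\varrho_{y,r})$, put $\lambda_i=-\int u\,d\varrho_{y_i,r}\le C_1L$, and let $\lambda$ be the mean of the $\lambda_i$. Then $\cE_j(u)+\tau\lambda\ge\tau sL/9$. Hence
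\[
\lambda\ge sL/9,\qquad\cE_j(u)\ge-\tau\lambda,
\]
and $\lambda_i\ge\lambda/2$ for at least $m_0$ indices.

For $k\in\mathbb Z$, let $u_k$ be the largest $\theta_j$-psh function below $\min(u+k,\phi_j)$, and put $c_k=\mu_j\{u_k=\phi_j\}$. The $c_k$ increase with $k$, and
\[
\sum_{k\le0}c_k\le1+\|u-\phi_j\|_{L^1(\mu_j)}\le C .
\]
We have $u_{k-1}\le u_k$ everywhere and $u_{k-1}\le u_k-1$ on $\{u_k=u+k\}$. So \eqref{concave} and \eqref{roof} give $\cE_j(u_{k-1})\le\cE_j(u_k)-(1-c_k)$. Since $u_k=u+k$ for $k\ll0$ and $\cE_j(u_k)\le0$, summation yields
\[
\cE_j(u)\le C-k(1-c_k)\qquad(k\ge1).
\]
For $k=\lfloor\lambda/4\rfloor$ we get $1-c_k\le5\tau$. Moreover $\int u_k\,d\varrho_{y_i,r}\le-sL/36$ for $m_0$ indices. Let $j\to\infty$ and then $r\to0$ along subsequences. By convexity of the means in $\log r$, the limit $v\le\phi$ has Lelong number at least $s/36$ at $m_0$ of the $y_i$. It also satisfies $\mu_0\{v<\phi\}\le5\tau$. This contradicts Lemma~\ref{few}.

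\smallskip
\noindent\textbf{Step 3: analyticity.}
Let $\widehat P\to P$ be a smooth modification, and let $A$ be the union of the exceptional locus and the preimage of $P\setminus P^\circ$. On a coordinate ball $U\subset\widehat P$, write $\theta=dd^cq$. The function
\[
\chi(y,r)=\tau\int q\,d\varrho_{y,r}-I(\varrho_{y,r}),\qquad r\in\CC^*,
\]
is defined when the closed balls $\overline B(y_i,|r|)$ lie in $U\setminus A$. We claim that it is psh.

It suffices to check this on $X_j$, using converging holomorphic coordinates and potentials on each ball. Let $(y,r)$ depend holomorphically on $\zeta$, and let $u_\zeta$ be the smooth family of normalized maximizers. Then
\[
\chi=(1-\tau)\int u_\zeta\,d\mu_j+\tau\int(q+u_\zeta)\,d\varrho_{y,r}-\cE_j(u_\zeta).
\]
The first two terms are averages along the holomorphic sections $\zeta\mapsto\text{const}$ and $\zeta\mapsto y_i(\zeta)+r(\zeta)z$. So $\partial_\zeta\partial_{\bar\zeta}$ of their sum is at least $\int c\,\MA(u_\zeta)$, and \eqref{semmes} proves the claim.

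By \eqref{lip}, $\chi$ is bounded above, hence increasing in $|r|$. Let $f$ be a tuple of holomorphic functions defining $A\cap U$, multiplied by a small constant, and shrink $U$. Then
\[
F(y,r)=\chi\Bigl(y,\,r\prod\nolimits_i|f(y_i)|\Bigr)
\]
extends to a psh function on $U^m\times\Delta$. If no $y_i$ lies in $A$, then $F(y,r)$ is finite for $r\ne0$, and by \eqref{scale} and \eqref{lip} its Lelong number at $(y,0)$ is $\lim I(\varrho_{y,r})/L$.

Let $W'$ be the closure of $W\cap(U\setminus A)^m$ in $U^m$. It is a union of irreducible components of $E_a(F)\cap\{r=0\}$, so it is analytic. Taking $\widehat P=P$, we see that
\[
D=(P\setminus P^\circ)\cup\{x:(x,\dots,x)\in\overline W\}
\]
is analytic. It misses $B_0$ by Step 2.

\smallskip
\noindent\textbf{Step 4: proof of (2).}
Suppose that for every $i$ there is $y_i\in\partial B(x,i\eta)$ with $v^r(y_i)<-sL/2$. The set $W'$ meets the small diagonal only over $\widehat D$. So, for large $N$, the \L ojasiewicz inequality shows that $y$ has distance at least $c\eta$ from $W'$. The same is true of the sets $\{y_i=y_k\}$ and $\{y_i\in A\}$. Hence $d((y,0),E_a(F))\ge c\eta$.

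Choose $\varrho=\varrho_{y,cr}$ with support in $\bigcup B(y_i,r)$. Lemma~\ref{loj}, the monotonicity of $\chi$, \eqref{scale} and \eqref{lip} give, for large $N$,
\[
I(\varrho)\le\tfrac32aL+C\log(1/\eta)\le2aL=\tfrac14\tau sL .
\]
On the other hand, \eqref{lower} with $\lambda=sL/2$ gives $I(\varrho)\ge\frac38\tau sL-C$. These are incompatible for large $N$. Finitely many charts cover $\widehat P$, so one $N$ works for all $x$.
\end{proof}

\section{Construction of K\"ahler currents}\label{sec:current}

We keep the notation of Proposition~\ref{pole}.

\begin{prop}\label{local}
Let $H_1,\dots,H_k\subset\widehat P$ be smooth compact K\"ahler hypersurfaces whose union contains $\widehat D$ near a point $x_1$. Then a positive multiple of the class of $\theta$ contains a closed positive current on $\widehat P$ which dominates $g$ near $x_1$.
\end{prop}

\begin{proof}
We allow $H_i=\emptyset$, and so assume $k\ge1$. Let $\sigma_i$ be the section defining $H_i$, with $|\sigma_i|\le1/4$. Choose a coordinate ball $B=\{|z|<1\}$ centered at $x_1$ on which $d(\cdot,\widehat D)\ge c\min_i|\sigma_i|$.

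We use two small parameters $\kappa$ and $\eps$. All constants are independent of $\eps$, and only those written $C_\kappa$ depend on $\kappa$. In Steps 1 and 2 we fix one hypersurface $H=\{\sigma=0\}$.

\smallskip
\noindent\textbf{Step 1: regularization in the second variable.}
Put
\[
\psi=\tfrac12\log(|\sigma|^2+\eps),\qquad r(y)=\kappa e^{N^2\psi(y)} .
\]
In each chart of a finite cover, $\psi+C|y|^2$ is psh. Average $\Phi(x,\cdot)+C|\cdot|^2$ against $\varrho_{y,r'}$, where $r'=r(y)e^{N^2C|y|^2}$. Since $\log r'$ is psh, the result is $\theta_x$-psh in $(x,y)$; subscripts indicate the factor from which a form is pulled back. By \eqref{scale}, these local functions differ by $O(1)$ on overlaps. Glue them by a regularized maximum with fixed cutoffs in $y$, as in \cite{BK}. We obtain a function $w(x)+u(x,y)$ with
\begin{equation}\label{u}
S+Cg_y+dd^cu\ge0,\qquad|u(x,y)-v_x^{r(y)}(y)|\le C,
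\end{equation}
where $S=\theta_x+dd^cw\ge0$. No positivity is lost in the $x$ direction. By \eqref{scale},
\[
C(\psi+\log\kappa)\le u\le C .
\]

The function $u(x,\cdot)$ is obtained from $v_x$ by a fixed operator, continuous from $L^1$ to $C^\infty$. All potentials constructed below are continuous functions of $v_x$. To prove inequalities for their Hessians, we may therefore convolve $\Phi$ locally in $x$, after adding a potential of $\theta$, and then let the radius tend to zero. So we assume that $u$ and $w$ are smooth. We still have $v_x\in\cV$, by convexity. If the radius is less than $\min r$, the bound $\nu(v_x,x)\ge s$ becomes
\begin{equation}\label{deep}
v_x\le s\log\bigl(d(x,\cdot)+r(x)\bigr)+C .
\end{equation}

Choose a Hermitian form $\beta_0$ on $\widehat P$ whose restriction to $H$ is closed. Put $\beta=A\beta_0+dd^ce^\psi$ with $A$ large. If $H=\{z_1=0\}$ locally, then $\beta\ge g+ce^{-\psi}i\,dz_1\wedge d\bar z_1$. The forms $d\beta_0$ and $dd^c\beta_0$ lie in the ideal generated by $z_1,\bar z_1,dz_1,d\bar z_1$. Hence
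\begin{equation}\label{torsion}
|d\beta|_\beta+|dd^c\beta|_\beta\le Ce^{\psi/2}.
\end{equation}
Also $\int\beta^n\le C$, because $e^\psi$ is bounded. We view $\beta$ on the second factor. For large $A$,
\[
T:=S+\beta+dd^cu\ge\tfrac12\beta,\qquad dT=d\beta .
\]

\smallskip
\noindent\textbf{Step 2: integration along the second factor.}
Let $p$ be the first projection. For $0\le l\le n$, define a function and a semipositive $(1,1)$-form on the first factor by
\[
M_l=p_*(T^l\wedge\beta^{n-l}),\qquad R_l=p_*(T^l\wedge\beta^{n+1-l}).
\]
Thus $R_0=0$. Since $|u|e^{\psi/2}\le C|\log\kappa|$, Stokes' theorem and \eqref{torsion} give
\[
M_l-M_{l-1}=p_*\bigl(u\,dd^c(T^{l-1}\wedge\beta^{n-l})\bigr)\le C|\log\kappa|\,M_{l-1}.
\]
Therefore
\begin{equation}\label{mass}
M_l\le C|\log\kappa|^n .
\end{equation}

Let $\chi(u)=u+e^{bu}$, with $b>0$ so small that $e^\psi\le C_\kappa\chi''(u)$. We have $1\le\chi'(u)\le C$. Put $\Xi=T^{l-1}\wedge\beta^{n+1-l}$. Then
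\begin{align*}
dd^c(\chi(u)\Xi)={}&\chi'(u)(T-S-\beta)\wedge\Xi+\chi''(u)\,du\wedge d^cu\wedge\Xi\\
&+\chi'(u)(du\wedge d^c\Xi-d^cu\wedge d\Xi)+\chi(u)\,dd^c\Xi .
\end{align*}
Restrict $x$ to a disc, so that these are forms of top degree. By \eqref{torsion} and $\beta\le2T$, the last term is at least $-C_\kappa\beta\wedge\Xi$. By Cauchy--Schwarz, the third term is at least
\[
-\chi''(u)\,du\wedge d^cu\wedge\Xi-Ce^\psi\chi''(u)^{-1}\beta\wedge\Xi .
\]
Using \eqref{mass}, we obtain $dd^cp_*(\chi(u)\Xi)\ge R_l-C_\kappa(R_{l-1}+S)$. By induction on $l$, a linear combination $F$ of these potentials satisfies
\begin{equation}\label{closed}
R_n\le C_\kappa S+dd^cF .
\end{equation}

Let $\mu_x$ be the restriction of $T^n$ to $\{x\}\times\widehat P$. For a fixed smooth function $h(y)$, put $f_h(x)=\int h\,d\mu_x$. Differentiating $hT^n$, and using \eqref{torsion}, \eqref{mass} and Cauchy--Schwarz, gives
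\begin{equation}\label{moment}
\pm dd^cf_h\le C_\kappa R_n,\qquad df_h\wedge d^cf_h\le C_\kappa R_n,
\end{equation}
with constants depending on $h$. From now on, $\mu_x$, $f_h$, $R_n$ and $F$ denote the sums of these objects over $H_1,\dots,H_k$. The estimates \eqref{mass}--\eqref{moment} remain valid.

\smallskip
\noindent\textbf{Step 3: the measure $\mu_x$ has mass near $x$.}
Let $G_\eps=\{x\in B:\min_i|\sigma_i(x)|^2>\eps\}$ and $c_0=(s/4)^n$. We claim that, for small $\kappa$,
\begin{equation}\label{atom}
\mu_x\bigl(B(x,m\kappa^{1/N})\bigr)\ge c_0\qquad(x\in G_\eps).
\end{equation}
Use the hypersurface for which $|\sigma_i(x)|$ is smallest, and put $r=r(x)$ and $\eta=r^{1/N}$. For small $\kappa$ we have $\eta\le d(x,\widehat D)^N$, and $r(y)$ is comparable with $r$ on $B(x,m\eta)$. By Proposition~\ref{pole}(2) and \eqref{u}, we have $u(x,\cdot)\ge\frac s2\log r-C$ on some sphere $\partial B(x,i\eta)$. By \eqref{deep}, we have $u(x,y)\le s\log r+C$ for $|y-x|\le r$.

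In coordinates, $\widetilde u=u(x,\cdot)+C|y|^2$ is psh, and $dd^c\widetilde u\le T$ on the fiber because $A$ is large. Compare it on $B(x,i\eta)$ with
\[
\ell=\tfrac s4\log\max(|y-x|,r)+\tfrac s2\log r-C' .
\]
For large $C'$ and small $\kappa$, the set $\{\widetilde u<\ell\}$ is relatively compact and contains $\{|y-x|\le r\}$. The comparison principle gives \eqref{atom}.

\smallskip
\noindent\textbf{Step 4: strict positivity.}
By \eqref{mass}, there is an integer $K\le C|\log\kappa|^n$ such that every $\mu_x$ has mass at most $Kc_0/2$. Divide $\{\frac12<|z|<1\}$ into $K$ shells of equal width. For the $l$-th shell choose two functions with values in $[0,1]$:
\begin{itemize}
\item $h_l$, supported in the shell and equal to $1$ on its middle half;
\item $\chi_l$, equal to $1$ inside and to $0$ outside, with $d\chi_l$ supported in the middle quarter.
\end{itemize}
Since $K\kappa^{1/N}\to0$ as $\kappa\to0$, we can fix $\kappa$ so that \eqref{atom} gives $f_{h_l}\ge c_0$ on $G_\eps\cap\operatorname{supp}d\chi_l$.

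Let $\zeta$ be a smooth function equal to $1$ on $[0,c_0/2]$ and to $0$ on $[3c_0/4,\infty)$. Put
\[
q=\sum_{l=1}^K\zeta(f_{h_l})^2\chi_l\,|z|^2 .
\]
On $G_\eps$, the $l$-th term vanishes near $\operatorname{supp}d\chi_l$. So \eqref{moment} and Cauchy--Schwarz give
\[
dd^cq\ge\frac12\Bigl(\sum_l\zeta(f_{h_l})^2\chi_l\Bigr)dd^c|z|^2-C_\kappa R_n\quad\text{on }G_\eps,
\]
and $dd^cq\ge-C_\kappa(R_n+g)$ on the rest of $B$. For each $x$, some $f_{h_l}(x)$ is at most $c_0/2$. So the sum in parentheses is at least $1$ on $\frac12B$. By \eqref{closed}, a fixed multiple of the class of $\theta$ contains currents $\Theta_\eps$ with
\[
\Theta_\eps\ge\tfrac12\mathbf 1_{\frac12B}\,dd^c|z|^2-C_\kappa\mathbf 1_{B\setminus G_\eps}\,g .
\]
Pairing with a Gauduchon metric bounds their masses. The measure of $B\setminus G_\eps$ tends to zero with $\eps$. A multiple of a weak limit of the $\Theta_\eps$ is the required current.
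\end{proof}

\begin{theo}\label{big}
If $P$ is approximable, the class of $\theta$ contains a K\"ahler current. In particular $P\in\cC$.
\end{theo}
\begin{proof}
We show by induction on $d$ that every connected closed $d$-dimensional submanifold $Z$ of an approximable $n$-fold $P$ is in class $\cC$. The case $d=0$ is trivial. By embedded resolution and the induction hypothesis, all proper subvarieties of $Z$ are in class $\cC$.

Let $V=N_Z\oplus\cO$. The manifold $p:\PP(V)\to Z$ is approximable by Proposition~\ref{cone}; for $d=n$ it is $P$ itself. Let $D\subsetneq\PP(V)$ be given by Proposition~\ref{pole}. For large $l$, the sheaf $p_*\mathcal I_D(l)$ is a nonzero sheaf of polynomials on the fibers. Let $\mathfrak b\subset\cO_Z$ be the ideal generated by their coefficients. Apply Lemma~\ref{components} to $\mathfrak b$, and put $\widehat P=\PP(V)\times_ZZ'$. The preimages $H_i\subset\widehat P$ of the components of the divisor of $\mathfrak b$ are smooth K\"ahler hypersurfaces, and they contain the exceptional locus.

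At any point of $Z'$, divide the above polynomials by a local generator of $\mathfrak b$. One of the quotients is not identically zero on the fiber. So every fiber of $\widehat P\to Z'$ has a point near which $\widehat D\subset\bigcup H_i$. A finite sum of currents from Proposition~\ref{local} then dominates $g$ on an open set meeting every fiber. By Lemma~\ref{push}, $Z'$ is in class $\cC$, and hence so is $Z$.

For $d=n$, this sum is itself a K\"ahler current on $\widehat P$ in a positive multiple of the class of $\theta$. Its direct image is a K\"ahler current on $P$.
\end{proof}

\section{Proof of the main theorems}

Theorem~\ref{sequence} follows from Proposition~\ref{start} and Theorem~\ref{big}.

Let $\pi$ be a normal degeneration, and put $\Sigma=X_0\setminus X_0^{\reg}$. By flatness, $\pi$ is a submersion on the manifold $\cX^\circ=\cX\setminus\Sigma$. So the $X_t$ converge on $X_0^{\reg}$ as $t\to0$.

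Suppose that a flat real class $\alpha_t$ is K\"ahler for $t$ in an open set. Its continuation over the universal cover of $\Delta^*$ has type $(1,1)$ everywhere, and is K\"ahler outside a countable set. This is \cite[Proposition 3.6]{Li}, which rests on \cite[Theorem 0.9]{DP04}. The number $\alpha_t^n$ is constant. To apply Theorem~\ref{sequence}, it therefore suffices to find K\"ahler forms $\omega_j\in\alpha_{t_j}$, with $t_j\to0$, whose masses are locally bounded on $X_0^{\reg}$.

\subsection{An auxiliary lemma}

\begin{lemm}\label{oka}
Fix a Hermitian form on $\cX$. There are a compact set $K\subset\cX^\circ$ and a constant $C$ such that, for small $t\ne0$, the mass of any K\"ahler form $\omega$ on $X_t$ is at most $C$ times its mass on $K\cap X_t$.
\end{lemm}
\begin{proof}
Embed $\cX$ in $\CC^M\times\Delta$ near a point of $\Sigma$, taken as the origin. Choose linear coordinates $z$ on $\CC^M$ such that the origin is isolated in $\Sigma\cap\{z_J=0\}$ whenever $|J|=n-2$. Let $\chi(z)$ and $\chi_J(z_J)$ be nonnegative cutoffs, equal to $1$ near $0$, such that $\operatorname{supp}d\chi\cap\operatorname{supp}\chi_J$ misses $\Sigma$. The form $\chi_J(dd^c|z_J|^2)^{n-2}$ is closed, so
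\[
\int_{X_t}\omega\wedge\chi_J(dd^c|z_J|^2)^{n-2}\wedge dd^c(\chi|z|^2)=0 .
\]
Summing over $J$ bounds the mass near the origin by the mass on a compact subset of $\cX^\circ$. Finitely many such neighborhoods cover $\Sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The condition is necessary by the Hodge decomposition in class $\cC$. Conversely, assume that $b_1=2h^{0,1}$ on $\widetilde X_0$. Both numbers are bimeromorphic invariants, so we may use the resolution of Lemma~\ref{normal}. The injection $H^1(\widetilde X_0,\RR)\to H^1(\widetilde X_0,\cO)$ is then bijective. Hence every $d$-exact real $(1,1)$-current on $\widetilde X_0$ is $dd^c$-exact.

The next argument is a singular version of the strongly Gauduchon mass bound of \cite{Po13}. Take $t_j\to0$ in a sector and K\"ahler forms $\omega_j\in\alpha_{t_j}$. Suppose that their total masses $M_j$ tend to infinity. By Lemma~\ref{oka}, a subsequence of $\omega_j/M_j$ converges on $X_0^{\reg}$ to a closed positive current $T\ne0$. Since $\alpha$ is flat, the pairing of $\omega_j$ with any closed compactly supported form on $X_0^{\reg}$ is eventually constant. So $T$ is $d$-exact.

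Extend $T$ to $\widetilde X_0$ by Lemma~\ref{normal}(1). Its de Rham class is a combination of exceptional divisors. Therefore $T=dd^cu$ on $X_0^{\reg}$ for a psh function $u$, which must be constant. This contradicts $T\ne0$. So a subsequence of the $M_j$ is bounded, and Theorem~\ref{sequence} gives $X_0\in\cC$.\qed

\subsection{Proof of Theorem~\ref{rational}}
Let $\alpha$ be the given class, and let $\rho:\widetilde X_0\to X_0$ be the resolution of Lemma~\ref{normal}. Since $R^1\rho_*\cO=0$, the exponential sequence gives $R^1\rho_*\RR=0$. The classes of the exceptional divisors are linearly independent by the negativity lemma. Thus
\[
H^1(X_0,\RR)=H^1(\widetilde X_0,\RR)=H^1(X_0^{\reg},\RR).
\]
After shrinking $\Delta$, it follows that
\begin{equation}\label{h1}
H^1(\cX^\circ,\RR)\to H^1(X_0^{\reg},\RR)\quad\text{is surjective.}
\end{equation}

\smallskip
\noindent\textbf{Step 1: topological extension of $\alpha$.}
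The obstruction to extending $\alpha$ to $\cX^\circ$ is its residue in $H^1(X_0^{\reg},\RR)$. By \eqref{h1}, we can remove it by subtracting the cup product of $d\arg t$ with a class in $H^1(\cX^\circ,\RR)$. This does not change the $\alpha_t$.

The set $\Sigma$ has codimension at least three in $\cX$, so $H^2(\cX^\circ,\RR)=IH^2(\cX,\RR)$. Let $\cX'\to\cX$ be a projective resolution which is isomorphic over $\cX^\circ$. By the decomposition theorem \cite{Sai}, the intersection complex of $\cX$ is a direct summand of the direct image of $\RR_{\cX'}$. Hence $\alpha$ extends to $\cX'$.

\smallskip
\noindent\textbf{Step 2: removal of the pole.}
We adapt \cite[Lemma 4.2]{Li} and \cite[Proposition 3.4]{Li2}. Represent $\alpha$ by a closed real form $\Omega$ on $\cX'$. The class of $\Omega^{0,2}$ is a section of the coherent sheaf $R^2\pi_*\cO_{\cX'}$ which vanishes over $\Delta^*$. So a power of $t$ annihilates it. Let $o$ be its restriction to $H^2(\cX^\circ,\cO)$, and let $l\ge0$ be minimal with $t^lo=0$. Solve $\bar\partial v=t^l\Omega^{0,2}$ on $\cX^\circ$. On $X_t$, the form
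\[
\gamma_t=\Omega-d\bigl(t^{-l}v+\overline{t^{-l}v}\bigr)
\]
has type $(1,1)$ and represents $\alpha_t$.

Suppose $l\ge1$. Choose $t_j\to0$ with $t_j^l/|t_j|^l\to\pm1$ and K\"ahler forms $\gamma_{t_j}+dd^cf_j$. Apply Lemma~\ref{normal}(3) to $|t_j|^lf_j$. This gives functions $u_\pm$ on $X_0^{\reg}$ with
\[
\mp d(v+\bar v)+dd^cu_\pm\ge0 .
\]
The sum $u_++u_-$ is psh, hence constant, so both currents vanish. Thus $v+\bar v-d^cu_+$ is a smooth closed real form. This shows that the class $[v]\in H^1(X_0^{\reg},\cO)$ comes from $H^1(X_0^{\reg},\RR)$. By \eqref{h1}, it lifts to $H^1(\cX^\circ,\cO)$. But the connecting map of
\[
0\to\cO_{\cX^\circ}\xrightarrow{\ t\ }\cO_{\cX^\circ}\to\cO_{X_0^{\reg}}\to0
\]
sends $[v]$ to $t^{l-1}o$. Hence $t^{l-1}o=0$, contrary to the choice of $l$.

So $l=0$, and the $\gamma_t$ converge smoothly on $X_0^{\reg}$. By Lemma~\ref{normal}(3), K\"ahler forms in the classes $\alpha_{t_j}$ have locally bounded mass along a subsequence. Theorem~\ref{sequence} gives $X_0\in\cC$.\qed

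\section{The projective case}

\begin{proof}[Proof of Theorem~\ref{projective}]
Only sufficiency needs proof. Apply the Baire argument of \cite[Lemma 5.1]{Li} over the universal cover of $\Delta^*$. It gives a flat integral class $\alpha_t$ of type $(1,1)$ which is ample at one point, and hence on an open set.

The proof of Theorem~\ref{main}, Proposition~\ref{start} and Theorem~\ref{big} give a K\"ahler current on $\widetilde X_0$. After scaling, its periods on $X_0^{\reg}$ are those of $\alpha$. Its class is therefore the sum of a rational class and a real combination of exceptional divisors. Adding a suitable effective real combination of these divisors gives a K\"ahler current in a rational class. By \cite{JS}, $\widetilde X_0$ is Moishezon.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} B.~Berndtsson and M.~P\u aun, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. 145 (2008).
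\bibitem{BK} Z.~B\l ocki and S.~Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{Bou} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem{BGL} S.~Boucksom, V.~Guedj and C.~H.~Lu, \emph{Volumes of Bott--Chern classes}, arXiv preprint, 2024.
\bibitem{Dar} T.~Darvas, \emph{The Mabuchi completion of the space of K\"ahler potentials}, Amer. J. Math. 139 (2017).
\bibitem{Dem90} J.-P.~Demailly, \emph{Cohomology of $q$-convex spaces in top degrees}, Math. Z. 204 (1990).
\bibitem{Dem92} J.-P.~Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem{DP04} J.-P.~Demailly and M.~P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).
\bibitem{GR} H.~Grauert and R.~Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956).
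\bibitem{GZ} V.~Guedj and A.~Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts Math. 26, 2017.
\bibitem{HPS} C.~Hacon, M.~Popa and C.~Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}, Contemp. Math. 712 (2018).
\bibitem{Ham} R.~S.~Hamilton, \emph{Deformation of complex structures on manifolds with boundary I}, J. Differential Geom. 12 (1977).
\bibitem{Har} R.~Harvey, \emph{Removable singularities for positive currents}, Amer. J. Math. 96 (1974).
\bibitem{Hi62} H.~Hironaka, \emph{An example of a non-K\"ahlerian complex-analytic deformation of K\"ahlerian complex structures}, Ann. of Math. 75 (1962).
\bibitem{Hi75} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. 97 (1975).
\bibitem{JS} S.~Ji and B.~Shiffman, \emph{Properties of compact complex manifolds carrying closed positive currents}, J. Geom. Anal. 3 (1993).
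\bibitem{Kis} C.~O.~Kiselman, \emph{Densit\'e des fonctions plurisousharmoniques}, Bull. Soc. Math. France 107 (1979).
\bibitem{Kol} J.~Koll\'ar, \emph{Moishezon morphisms}, arXiv:2102.02614.
\bibitem{Li} M.-L.~Li, \emph{Holomorphic limits of K\"ahler manifolds}, arXiv:2409.19957.
\bibitem{Li2} M.-L.~Li, \emph{Smooth limits of compact K\"ahler manifolds with vanishing first Chern class, I}, arXiv:2611.11925.
\bibitem{LS} K.~Liu and Y.~Shen, \emph{Families of compact complex manifolds with a K\"ahler fibre}, arXiv:2612.03350.
\bibitem{Loo} E.~Looijenga, \emph{Rational surfaces with an anticanonical cycle}, Ann. of Math. 114 (1981).
\bibitem{Po13} D.~Popovici, \emph{Deformation limits of projective manifolds: Hodge numbers and strongly Gauduchon metrics}, Invent. Math. 194 (2013).
\bibitem{Sai} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).
\bibitem{Sem} S.~Semmes, \emph{Complex Monge--Amp\`ere and symplectic manifolds}, Amer. J. Math. 114 (1992).
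\bibitem{Tos} V.~Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.
\bibitem{Vu} D.-V.~Vu, \emph{Derivative of volumes of big cohomology classes}, arXiv preprint, 2023.
\bibitem{WN} D.~Witt Nystr\"om, \emph{Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, J. Differential Geom. 128 (2024).
\bibitem{XZ} M.~Xia and K.~Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.
\end{thebibliography}

\end{document}
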